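# Sublinear-Time Access to Linear Recurrences and Sparse Polynomials over Finite Rings

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how fast one can read arbitrary terms of a linear recurrence of order $k$. Fiduccia's algorithm of 1985 takes nearly linear time in $k$ per term, so $k$ scattered terms cost nearly quadratic time. The same quadratic cost appears when a polynomial with $k$ terms is evaluated at $k$ points, or is reduced modulo a polynomial of degree $k$.

First, we break these bounds over every finite field and modulo every integer, whenever the indices or degrees are polynomially bounded. For all constants $c$ and $\eta>0$, a recurrence can be preprocessed in time $\widetilde O(k^{1+\eta})$ so that any term of index below $k^c$ is returned in time $\widetilde O(k^{1-\varepsilon})$, where $\varepsilon=\varepsilon(c,\eta)>0$. The same bounds hold for evaluating a sparse polynomial. All three batch problems thus have truly subquadratic algorithms. These are deterministic and exact, and use no fast matrix multiplication.

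Second, we show that the saving must vanish as $c$ grows, already over $\mathbb F_2$, unless the Orthogonal Vectors Hypothesis fails.

## 1 Introduction.

Jumping to a distant term of a linearly recurrent sequence is a basic task of algebraic computation. It is how one skips ahead in a shift-register generator, extracts a coefficient of a rational generating function, or counts walks of a prescribed length. Algorithms logarithmic in the index go back at least to Miller and Spencer Brown [MS66]. Fiduccia [Fid85] made the dependence on the order nearly linear.

Formally, we are given elements $g_0,\dots,g_{k-1}$ and $u_0,\dots,u_{k-1}$ of a ring $R$, which define a sequence by
$$u_{n+k}=g_{k-1}u_{n+k-1}+\dots+g_0u_n .$$
We want $u_n$ for many unrelated indices $n<D$. Fiduccia's algorithm computes $X^n$ modulo the characteristic polynomial, using $\widetilde O(k\log D)$ ring operations per index.

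Later work improved the constant factor [BM21] and the case of repeated characteristic roots [HMS18]. Consecutive terms can be produced at polylogarithmic amortized cost by power series division. Ziegler [Zie05] studied batches of arbitrary indices, but his cost per index is at least linear in $k$. To our knowledge, the best general bound for $k$ arbitrary indices is still $\widetilde O(\min\{D,k^2\log D\})$: list the whole sequence, or treat the indices one by one.

The transposed problem is the evaluation of a polynomial with $k$ terms and degree below $D$. For dense polynomials over finite rings, Kedlaya and Umans [KU11] gave a data structure with almost linear preprocessing and polylogarithmic query time. Dense multivariate multipoint evaluation is also well understood [Uma08, KU11, BGGKU22]. These methods pay for every possible monomial, present or not. Fischer, Kallmayer and Wennmann [FKW25] point to the sparse case as open. For the remainder of a sparse polynomial modulo a dense one, the method in Roche's survey [Roc18] is repeated squaring for each term. So in all these problems, each term has had to meet each point or root separately.

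**Our results.** We determine when this can be avoided.

- If $D\le k^c$ for any constant $c$, then almost linear preprocessing gives truly sublinear queries, both for recurrences and for sparse polynomials. The batch problems are truly subquadratic.
- A saving in the exponent that is independent of $c$ would give a truly subquadratic algorithm for Orthogonal Vectors. This holds for recurrences over each fixed prime field.

## 2 Computational Tasks and Statement of Results.

Throughout, $R=(\mathbb Z/M)[z]/(h)$, where $M\ge2$ and $h$ is monic of degree $\Delta\ge1$. This covers all finite fields and all rings $\mathbb Z/M$. We write $L=\log|R|$, with logarithms in base 2. Running times are on a word RAM with logarithmic word size. The notation $\widetilde O$ hides factors polynomial in $\log k$ and $\log L$, and constants depending on $c$ and $\eta$.

| Task | Input | Question |
|---|---|---|
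| Recurrence Access | A recurrence of order $k$, to be preprocessed | Given $n<k^c$, return $u_n$ |
| Many Terms | A recurrence of order $k$, and $k$ indices below $k^c$ | Return the $k$ terms |
| Sparse Multipoint Evaluation | $f\in R[X]$ with at most $k$ terms and degree below $k^c$, and $k$ points of $R$ | Return the $k$ values |
| Sparse Remainder | $f$ as above, and a monic $g$ of degree at most $k$ | Return $f \bmod g$ |

*Figure 1: The four tasks, for a constant $c\ge 2$.*

**Theorem 1 (Sublinear access to recurrences; proved in Section 10).** For all $c\ge2$ and $0<\eta\le1$ there is $\varepsilon=(\eta/c)^{O(1)}$ such that Recurrence Access over $R$ has a deterministic solution with
$$\text{preprocessing time }\ \widetilde O(k^{1+\eta}L)\qquad\text{and query time }\ \widetilde O(k^{1-\varepsilon}L).$$
In particular, Many Terms is solvable in time $\widetilde O(k^{2-1/\mathrm{poly}(c)}L)$.

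**Theorem 2 (Sparse polynomials; proved in Section 10).** Let $f\in R[X_1,\dots,X_r]$ have at most $k$ terms and degree below $D_i$ in $X_i$, where $D_i\ge2$ and $\prod_iD_i\le k^c$. Then $f$ can be preprocessed, and evaluated at any query point of $R^r$, deterministically and within the bounds of Theorem 1. Sparse Multipoint Evaluation and Sparse Remainder are solvable in deterministic time $\widetilde O(k^{2-1/\mathrm{poly}(c)}L)$.

In the Orthogonal Vectors problem (OV) we are given $A,B\subseteq\{0,1\}^d$ of size $n$. We must decide whether $\langle a,b\rangle=0$ for some $a\in A$ and $b\in B$.

**Conjecture 1 (Orthogonal Vectors Hypothesis; see [Wil05, GIKW19]).** There is no $\delta>0$ such that, for every constant $C$, a bounded-error algorithm solves OV in dimension $\lceil C\log n\rceil$ in time $O(n^{2-\delta})$.

**Theorem 3 (The saving cannot be uniform; proved in Section 11).** Fix a prime $p$ and constants $0<\delta<1$ and $\Gamma\ge1$. Suppose that one of the following holds for every $c$, with bounded-error algorithms allowed.

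1. Many Terms over $\mathbb F_p$ is solvable in time $O(k^{2-\delta})$.
2. Sparse Remainder over $\mathbb F_p$ is solvable in time $O(k^{2-\delta})$.
3. Sparse Multipoint Evaluation over all fields $\mathbb F_q$ of characteristic $p$ is solvable in time $k^{2-\delta}\,\mathrm{poly}(\log q)$.
4. Recurrence Access over $\mathbb F_p$ is solvable with preprocessing time $O(k^\Gamma)$ and query time $O(k^{1-\delta})$.

Then Conjecture 1 fails. Moreover, suppose that $k$ terms with indices below an arbitrary bound $D$ can be computed over $\mathbb F_p$ in time $k^{2-\delta}\,\mathrm{poly}(\log D)$. Then OV is solvable in time $n^{2-\delta}\,\mathrm{poly}(d)$ in every dimension $d$.

**On the role of the hypothesis.** Theorems 1 and 2 are unconditional, and Theorem 3 is a direct reduction from OV. Refutations of the Exponential Time Hypothesis have recently been reported (see [FJPU26]), so we make no appeal to the hardness of satisfiability. We know of no refutation of Conjecture 1. The last part of Theorem 3 gives hardness under the weaker, moderate-dimension form of the hypothesis [GIKW19].

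## 3 Technical overview.

Write an index in binary, as a vector $a\in\{0,1\}^d$ with $d=O(\log k)$. All our tasks then become sums of about $k$ weighted monomials $y^a=\prod_i y_i^{a_i}$. Chinese remaindering moves such a sum to fields of polylogarithmic size. There, discrete logarithms turn $y^a$ into an inner product $\langle a,t\rangle$ modulo a small number $m$. It remains to count how often each residue occurs. The counts are integers, so it suffices to approximate sums of the numbers $\exp(2\pi i\langle a,\theta\rangle)$, with $\theta\in[0,1)^d$.

A Taylor polynomial of degree $J$ expresses such a sum through the moments $\sum\langle a,\theta\rangle^j$ with $j\le J$. If $J$ is a small fraction of $\log k$, these moments can be read from a table of size about $\sqrt k$. The obstacle is that $\langle a,\theta\rangle$ can be of order $d$, far outside the range in which this Taylor polynomial is accurate.

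We remove the obstacle by periodicity. Replacing $\theta_i$ by $\theta_i-1$ does not change the exponential. If we do so with probability $\theta_i$, each coordinate gets mean zero, and the inner product is typically $O(\sqrt d)$. Only a polynomially small fraction of the summands stays outside the accurate range. We list these exceptions and add them directly, and the moments account for all the others.

## 4 Preliminaries and Notation.

We write $\chi(x)=\exp(2\pi ix)$, use the convention $0^0=1$, and identify $a\in\{0,1\}^d$ with its support. The all-ones vector is $\mathbf 1$. The bracket $[\,\cdot\,]$ is 1 if its argument is true and 0 otherwise.

We use the following operations, each of which takes quasi-linear time [GG13]:

- multiplication of polynomials over $R$, division by a monic polynomial, and division of power series by a series with constant term 1;
- dense multipoint evaluation and interpolation over a finite field;
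- reduction of an integer modulo many primes, and Chinese remaindering.

A transposed Vandermonde system $\sum_{x}v_xx^j=b_j$ $(0\le j<N)$, with $N$ distinct nonzero nodes $x$ in a field, can also be solved with a quasi-linear number of field operations [KL88]. For fixed $p$, one can construct $\mathbb F_{p^\mu}$ and find roots of polynomials over it in deterministic polynomial time [Sho90, GG13].

Hoeffding's inequality [Hoe63] states that if $X$ is a sum of at most $b$ independent mean-zero variables, each confined to an interval of length 1, then $\Pr[|X|>w]\le2\exp(-2w^2/b)$.

Our two intermediate problems each have two versions, depending on which side is stored.

**Definition 1 (Residue counting).** We store a list of at most $k$ vectors $a\in\{0,1\}^d$, and the query is a vector $t\in(\mathbb Z/m)^d$. Alternatively, we store the vectors $t$ and the query is $a$. Each stored item forms a pair $(a,t)$ with the query. The answer gives, for every $r\in\mathbb Z/m$, the number $N_r$ of pairs with $\langle a,t\rangle=r$.

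**Definition 2 (Monomial sums over a ring).** We store a list of at most $k$ items $(v,a)$, and the query is $y$. Alternatively, we store items $(v,y)$ and the query is $a$. Here $a\in\{0,1\}^d$, while $v$ and the $d$ coordinates of $y$ lie in the ring. The answer is the sum of $v\,y^a$ over the items.

Given $c,\eta,\varepsilon$, we say that such a problem is *solvable with overhead $F$* if, for $d\le c\log k$, both versions have deterministic solutions with preprocessing time $\widetilde O(Fk^{1+\eta})$ and query time $\widetilde O(Fk^{1-\varepsilon})$.

## 5 Techniques and Comparison with Earlier Work.

### 5.1 Previous techniques.

Lifting to the integers and applying Chinese remaindering repeatedly is the method of Kedlaya and Umans [KU11]. Taylor expansion of exponential sums is classical; see for example [OS88].

Bringmann, Kapralov, Makarov, Nakos, Yagudin and Zandieh [BKM+21] discard the integer parts of phases and expand an exponential sum in the moments of inner products. They recover the moments from the sum, and so prove OV-hardness of sparse multipoint evaluation over $\mathbb C$ at quasi-polynomial degree. Our Lemma 4 uses this correspondence in the opposite direction.

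The use of a low-degree polynomial that is correct on a concentration window appears in the work of Alman and Williams on probabilistic polynomials and on the non-rigidity of Hadamard matrices [AW15, AW17]. Fourier matrices are not rigid either [DL20], which has recently been exploited for convolution problems [FJPU26]. Data structures for online OV in dimension $c\log k$ have bounds of the same shape as ours [Cha17, GGKS26]. They detect or report vectors, whereas we must sum $k$ contributions that are in general all nonzero.

### 5.2 Our techniques.

The algorithm applies randomized rounding, derandomized by conditional expectations [Rag88], to the *representatives* of discrete logarithms. This introduces no error, and the resulting window does not depend on the modulus $m$. That matters because our moduli exceed $d$. Exact interpolation on the integers in a window of width $m\sqrt d$ would need degree larger than $d$.

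The lower bound starts from Umans' use of Frobenius powers to pack several variables into one [Uma08], which builds on [PV05, GR08]. One application gives indices of size $k^{O(\log\log k)}$. We iterate it on a tree of growing arity and obtain polynomial indices. Chen [Che18] used recursion to reduce the dimension of OV over the integers, and Saha, Xu and Ye [SXY26] recently strengthened his result. We need neither of these reductions.

### 5.3 Limits of the results.

The saving $\varepsilon$ is very small, and we claim no practical speedup. The algorithms use the bit representation of $R$, so they give no bounds on arithmetic complexity over infinite fields. Item 3 of Theorem 3 needs extension fields. We prove no lower bound for evaluation at points of a large prime field.

## 6 Roadmap.

Section 7 proves the packing lemma in the form that we need. Section 8 develops lifts and moments, and Section 9 uses them to solve residue counting. Section 10 derives Theorems 1 and 2. Section 11 proves Theorem 3, and does not depend on Sections 8–10.

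## 7 Machinery from Previous Work: Packing Variables by Frobenius Powers.

The following is a variant of the construction in [Uma08].

**Lemma 1 (Merging $s$ variables).** Let $s,E\ge2$, and let $Q\ge s^2E$ be a power of $p$. Let $K$ be a finite field containing $\mathbb F_{Q^{Q-1}}$. There are weights $w_j\in K$ and maps $x_j:K^s\to K$, for $1\le j<Q$, such that
$$\prod_{r=0}^{s-1}y_r^{e_r}=\sum_{j=1}^{Q-1}w_j\,x_j(y)^{\,e_0+e_1Q+\dots+e_{s-1}Q^{s-1}}$$
for all $y\in K^s$ and all integers $0\le e_r<E$. For fixed $p$, the weights and maps are computable in time $\mathrm{poly}(Q,\log|K|)$.

*Proof.* Let $\omega$ generate $\mathbb F_Q^*$, and let $z_1,\dots,z_{Q-1}$ be the roots of $Z^{Q-1}-\omega$. They are distinct because $p\nmid Q-1$. They satisfy $z_j^{Q^r}=\omega^rz_j$ for all $r\ge 0$, and the case $r=Q-1$ shows that they lie in $K$.

The elements $\omega^0,\dots,\omega^{s-1}$ are distinct, and the $Q$-th power map is a bijection of $K$. So there is $G\in K[Z]$ of degree below $s$ with $G(\omega^r)^{Q^r}=y_r$ for all $r<s$. Let $G_r$ arise from $G$ by raising each coefficient to the power $Q^r$. Then
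$$G_r(\omega^r)=y_r,\qquad G_r(\omega^rz_j)=G(z_j)^{Q^r}.$$

The polynomial $H(Z)=\prod_rG_r(\omega^rZ)^{e_r}$ has degree at most $s(s-1)(E-1)\le Q-2$. Hence $H(1)=\sum_jw_jH(z_j)$, where the $w_j$ are the Lagrange weights of the nodes $z_j$ at the point 1. This is the claimed identity, with $x_j(y)=G(z_j)$. The computation needs only root finding, powering and interpolation. ∎

## 8 Lifts of Phases and their Moments.

Let $d\le c\log k$ with $c\ge 2$. Round $k$ and $c$ up to powers of two, so that all thresholds below are rational. We may assume that $k$ is large in terms of $c$. Put
$$\lambda=\log k,\quad \gamma=\frac1{16\log c},\quad J=\lceil\gamma\lambda\rceil\ge3,\quad \beta=\frac{\gamma}{400\,c^{17}},\quad \varepsilon_0=8\beta^2 .$$
Thus $\varepsilon_0=c^{-O(1)}$ and $\varepsilon_0<1/4$. Partition the $d$ coordinates into at most $10c$ *blocks*, each of size at most $b=\lfloor\lambda/4\rfloor$.

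**Definition 3 (Lifts and exceptional pairs).** A *lift* of $\theta\in[0,1)^d$ is a vector $\tau$ with $\tau_i\in\{\theta_i,\theta_i-1\}$ for all $i$. A pair $(a,\tau)$ is *heavy* on a block $I$ if $|\langle a_I,\tau_I\rangle|>\beta\lambda$. It is *exceptional* if it is heavy on some block.

Every lift satisfies $\chi(\langle a,\tau\rangle)=\chi(\langle a,\theta\rangle)$. Heaviness on $I$ depends only on the *pattern* $a_I$ and on $\tau_I$, so lifts can be chosen block by block. All our vectors $\theta$ have denominator $m$. In this section, time bounds omit factors polynomial in $\log m$.

**Lemma 2 (Random lifts).** Fix a block $I$ and a vector $\theta$. Independently for $i\in I$, let $\tau_i=\theta_i-1$ with probability $\theta_i$, and $\tau_i=\theta_i$ otherwise. Then each fixed pattern is heavy with probability at most $2k^{-\varepsilon_0}$.

*Proof.* Each $\tau_i$ has mean zero and lies in an interval of length 1. Hoeffding's inequality bounds the probability by
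$$2\exp(-2\beta^2\lambda^2/b)\le2\exp(-8\beta^2\lambda)\le2k^{-\varepsilon_0}. \qquad ∎$$

Let $\mathcal S$ be the family of sets of fewer than $J$ coordinates. For $S\in\mathcal S$ and $0\le j<J$, define
$$C_{j,S}(\tau)=\sum_{U\subseteq S}(-1)^{|S\setminus U|}\Big(\sum_{i\in U}\tau_i\Big)^j .$$

**Lemma 3 (Short expansion of moments).** We have $|\mathcal S|\le\sqrt k$. For all $a\in\{0,1\}^d$ and $j<J$,
$$\langle a,\tau\rangle^j=\sum_{S\in\mathcal S}[S\subseteq a]\;C_{j,S}(\tau).\tag{1}$$
Given $\tau$, all the $C_{j,S}(\tau)$ can be computed exactly in time $\widetilde O(k^{9/16})$.

*Proof.* The sets in $\mathcal S$ have size at most $\gamma\lambda$. Therefore
$$|\mathcal S|\,(\gamma/c)^{\gamma\lambda}\le(1+\gamma/c)^d\le e^{\gamma\lambda},$$
which gives $|\mathcal S|\le k^{\gamma\log(ec/\gamma)}$. Since $c\ge 2$, we have $\log(ec/\gamma)=\log(16e)+\log c+\log\log c\le8\log c$. So the exponent is at most $1/2$.

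On the Boolean cube, $\langle a,\tau\rangle^j$ is a multilinear polynomial in $a$ of degree at most $j$. Möbius inversion shows that its coefficients are the $C_{j,S}(\tau)$. Each of these is a sum of at most $2^J=O(k^{1/16})$ rationals with denominator $m^j$ and absolute value at most $d^{\,j}$. ∎

**Lemma 4 (From moments to the exponential sum).** Consider a list of at most $k$ pairs $(a,\tau)$. Suppose that we know its moments $\sum\langle a,\tau\rangle^j$ for all $j<J$, and the sublist $\mathcal X$ of its exceptional pairs. Then $\sum\chi(\langle a,\tau\rangle)$ can be computed with error at most $1/4$ in time $\widetilde O(1+|\mathcal X|)$.

*Proof.* If a pair is not exceptional, then $x=\langle a,\tau\rangle$ satisfies
$$|x|\le10c\,\beta\lambda=\frac{\gamma\lambda}{40}\,c^{-16}\le\frac J{40}\,2^{-1/\gamma}.$$
Taylor's theorem, together with $J!\ge(J/e)^J$ and $2\pi e<20$, gives
$$\Big|\chi(x)-\sum_{j<J}\frac{(2\pi ix)^j}{j!}\Big|\le\frac{(2\pi|x|)^J}{J!}\le2^{-J}\,2^{-J/\gamma}\le\frac1{8k}.$$

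Subtract the contributions of $\mathcal X$ from the moments, in exact arithmetic. Substituting the remaining moments into the Taylor polynomial gives the sum over the non-exceptional pairs with error at most $1/8$. Then add the terms of $\mathcal X$ one by one. All rationals involved have polylogarithmic length, so polylogarithmically many bits of precision keep the total rounding error below $1/8$. ∎

## 9 Residue Counting in Sublinear Time.

**Lemma 5 (Residue counting).** For all $c\ge2$ and $0<\eta\le1$, residue counting is solvable with overhead $\mathrm{poly}(m)$ and $\varepsilon=(\eta/c)^{O(1)}$.

*Proof.* We first obtain preprocessing time $\widetilde O(k^2)$ and query time $\widetilde O(k^{1-\varepsilon_0})$, up to factors $\mathrm{poly}(m)$.

For $u\in\mathbb Z/m$, let $F_u=\sum\chi(u\langle a,t\rangle/m)$, where the sum is over the pairs formed by the query. Fourier inversion gives
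$$N_r=\frac1m\sum_u\chi(-ur/m)\,F_u .$$
If every $F_u$ is known within $1/4$, then so is $N_r$, and rounding recovers it. We treat each $u$ separately and put $\theta=(ut\bmod m)/m$. By Lemma 4, it is enough to choose lifts for which we can produce the moments and list the exceptional pairs in time $\widetilde O(k^{1-\varepsilon_0})$.

**Case 1: the vectors $a$ are stored.** For every $S\in\mathcal S$, store the number $n_S$ of items with $S\subseteq a$. For every block, sort the items into buckets by their pattern, and record the bucket sizes. This takes time $\widetilde O(k^{3/2})$.

Given a query, process each block $I$ as follows. Try all of the at most $2^b$ lifts of $\theta_I$. For each lift, count the heavy items by going through the at most $2^b$ bucket sizes. Keep a lift with the fewest heavy items. This takes time $\widetilde O(4^b)=\widetilde O(\sqrt k)$.

By Lemma 2 and averaging, the chosen lift has at most $2k^{1-\varepsilon_0}$ heavy items. Reading the heavy buckets of all blocks, and removing repeated occurrences of the same item, lists the exceptional pairs in time $\widetilde O(k^{1-\varepsilon_0})$.

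Let $\tau$ be the concatenation of the chosen lifts. By (1), the moments are $\sum_Sn_SC_{j,S}(\tau)$. They are computed in time $\widetilde O(k^{9/16})$.

**Case 2: the vectors $t$ are stored.** Now the lifts must be fixed in advance and must work for every query. Split the items into $O(k^{1-\varepsilon_0})$ runs of length at most $k^{\varepsilon_0}$. Fix a run and a block $I$. We choose the lifts $\tau_I$ of the items of the run one after another.

For a pattern $\alpha\in\{0,1\}^I$, let $\mathrm{load}(\alpha)$ be the number of items of the run handled so far for which $\alpha$ is heavy. Define the potential
$$\Psi=\sum_\alpha2^{\mathrm{load}(\alpha)}.$$
Initially $\Psi\le2^b$. By Lemma 2, a random lift of the next item multiplies $\Psi$ by at most $1+2k^{-\varepsilon_0}$ in expectation. We try all lifts and take one that minimizes $\Psi$, in time $\widetilde O(4^b)$.

At the end of the run we have $\Psi\le e^22^b$, so every load is at most $b+2$. Summing over the runs, each pattern is heavy for $\widetilde O(k^{1-\varepsilon_0})$ items. For each block and each pattern, store the list of these items. Also store the sums $\sum_\tau C_{j,S}(\tau)$ over all items. The preprocessing takes time $\widetilde O(k^{25/16})$.

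Given a query $a$, the exceptional items form the union of the lists of its patterns $a_I$. By (1), the $j$-th moment is the sum of the stored values with index $(j,S)$ over those $S\in\mathcal S$ with $S\subseteq a$. Both are obtained in time $\widetilde O(k^{1-\varepsilon_0})$.

**Reducing the preprocessing time.** Split the stored list into $O(k^{1-\eta})$ pieces of length at most $k'=\lceil k^\eta\rceil$. Since $d\le(c/\eta)\log k'$, the construction above applies to each piece with $c/\eta$ in place of $c$. Let $\varepsilon_0'=(\eta/c)^{O(1)}$ be the corresponding saving. A query adds up the counts of all pieces. The total preprocessing time is $\widetilde O(k^{1-\eta}k^{2\eta})$, and the query time is $\widetilde O(k^{1-\eta\varepsilon_0'})$. ∎

## 10 Translation of Recurrences and Sparse Polynomials to Residue Counting.

### 10.1 Monomial sums.

In the next two lemmas, $\varepsilon$ is the constant of Lemma 5.

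**Lemma 6 (Small fields).** For a prime $\ell>2d$, monomial sums over $\mathbb F_\ell$ are solvable with overhead $\mathrm{poly}(\ell)$.

*Proof.* Suppose first that no point $y$ has a zero coordinate. Find a generator $\omega$ of $\mathbb F_\ell^*$, and use a table of logarithms to write $y_i=\omega^{t_i}$. Then $y^a=\omega^{\langle a,t\rangle}$. For each $v\in\mathbb F_\ell$, apply Lemma 5 with $m=\ell-1$ to the items of weight $v$. If $N_{v,r}$ are the resulting counts, the answer is $\sum_{v,r}N_{v,r}\,v\,\omega^r$.

For a general point $y$, at most $d$ values $\sigma\in\mathbb F_\ell$ give $y+\sigma\mathbf 1$ a zero coordinate. Choose $d+1$ other values $\sigma_0,\dots,\sigma_d$. The expression $(y+\sigma\mathbf 1)^a$ has degree at most $d$ in $\sigma$, so interpolation gives
$$y^a=\sum_{j=0}^d\xi_j\,(y+\sigma_j\mathbf 1)^a ,$$
where the $\xi_j$ and $\sigma_j$ do not depend on $a$. If $y$ is the query, we make $d+1$ queries. If the points are stored, we build $d+1$ structures, of which the $j$-th holds the items $(v\xi_j,\ y+\sigma_j\mathbf 1)$. ∎

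**Lemma 7 (Any modulus).** For every integer $P\ge2$, monomial sums over $\mathbb Z/P$ are solvable with overhead $\mathrm{poly}(\log P)$.

*Proof.* Represent weights and coordinates by integers in $[0,P)$. Over the integers, the sum then lies in $[0,kP^{d+1})$. It is determined by its residues modulo the $\lceil\log(kP^{d+1})\rceil$ smallest primes above $2d$. The number and the size of these primes are polynomial in $\log k$ and $\log P$. Apply Lemma 6 to each of them, reconstruct the integer, and reduce it modulo $P$. ∎

### 10.2 From the ring to the integers.

Let $d=O(\log k)$. Call an expression *small* if it is a sum of at most $k^{d+1}$ products, each of at most $d+1$ elements of $R$.

**Lemma 8 (Kronecker substitution).** There are $B=\widetilde O(L)$ and a map $x\mapsto\bar x$ from $R$ to the nonnegative integers with the following property. Evaluating a small expression on the integers $\bar x$ gives a value in $[0,2^B)$, from which its value in $R$ can be recovered. The map and the recovery take time $\widetilde O(L)$.

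*Proof.* Represent each element by a polynomial in $\mathbb Z[z]$ of degree below $\Delta$, with coefficients in $[0,M)$. A small expression in these polynomials has degree below $(d+1)\Delta$. Its coefficients are nonnegative, and setting $z=1$ shows that they are at most $(k\Delta M)^{d+1}$.

Let $Z$ be the least power of two above this bound, and let $\bar x$ be the value at $z=Z$ of the representative of $x$. The base-$Z$ digits of the integer result are the coefficients of the polynomial result. We reduce that polynomial modulo $M$ and $h$. We may take
$$B=(d+1)\Delta\log Z=O\big(d^2\Delta\log(k\Delta M)\big)=\widetilde O(L). \qquad ∎$$

Put $N=dk$, and let $\mathcal P$ consist of the $B$ smallest primes above $N$. A sieve finds them in time $\widetilde O(N+B)$. Their product exceeds $2^B$, and each has $O(\log(kL))$ bits. So it is enough to compute the integer value of a small expression modulo each $P\in\mathcal P$. For these moduli, the overhead of Lemma 7 is $\widetilde O(1)$.

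### 10.3 The main algorithms.

**Proof of Theorem 1.** Let $d=\lceil c\log k\rceil$ and $g=X^k-\sum_{i<k}g_iX^i$. Define an $R$-linear form $\Lambda$ on $R[X]$ by $\Lambda(X^n)=u_n$. The recurrence says that $\Lambda$ vanishes on all multiples of $g$. Let
$$Y_i=X^{2^i}\bmod g\qquad(0\le i<d).$$
If $a$ is the vector of binary digits of $n$, then $X^n\equiv Y^a\pmod g$. Hence
$$u_n=\Lambda(Y^a).\tag{2}$$

We do not reduce the product $Y^a$ modulo $g$. Its degree is below $N$, so (2) is a small expression in $u_0,\dots,u_{N-1}$ and the coefficients of the $Y_i$. Its integer version is $\bar\Lambda(\bar Y^a)$, where bars are applied to all coefficients and $\bar\Lambda(X^j)=\bar u_j$ for $j<N$.

*Preprocessing.* Compute the $Y_i$ by repeated squaring, and $u_0,\dots,u_{N-1}$ by power series division. Reduce their integer versions modulo all $P\in\mathcal P$. This takes time $\widetilde O(kL)$. Then, for each $P\in\mathcal P$, perform three steps.

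1. Solve $\sum_{x=1}^Nv_xx^j\equiv\bar u_j\pmod P$, for $0\le j<N$. The nodes are distinct and nonzero because $P>N$.
2. Compute $y_x=(\bar Y_0(x),\dots,\bar Y_{d-1}(x))\bmod P$ for $x=1,\dots,N$.
3. Store the $N$ items $(v_x,y_x)$ using Lemma 7, with $N$ in place of $k$ and $2c$ in place of $c$.

For each prime, steps 1 and 2 take time $\widetilde O(k)$, and step 3 takes time $\widetilde O(k^{1+\eta})$.

*Query.* By step 1, $\bar\Lambda(G)\equiv\sum_xv_xG(x)\pmod P$ for every integer polynomial $G$ of degree below $N$. In particular,
$$\bar\Lambda(\bar Y^a)\equiv\sum_{x=1}^Nv_x\,y_x^{\,a}\pmod P .$$
This is one query to the structure for $P$. Chinese remaindering and Lemma 8 then give $u_n$. There are $\widetilde O(L)$ primes, so the query time is $\widetilde O(k^{1-\varepsilon}L)$.

For Many Terms, take $\eta=1/2$ and make $k$ queries. ∎

**Proof of Theorem 2.** Introduce one variable for each power $X_i^{2^j}$ with $j<\lceil\log D_i\rceil$. There are $d\le2c\log k$ such variables, and in them $f$ becomes a multilinear polynomial $\sum v\,y^a$ with at most $k$ terms. For each $P\in\mathcal P$, store the items $(\bar v\bmod P,\ a)$ using Lemma 7.

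Given a query point, compute its powers $y\in R^d$ by repeated squaring. The value $\sum v\,y^a$ is a small expression. We obtain it by querying each structure at $\bar y\bmod P$, and then applying Chinese remaindering and Lemma 8. The time bounds are as in Theorem 1. Taking $\eta=1/2$ and making $k$ queries solves Sparse Multipoint Evaluation.

For Sparse Remainder, let $Y_i=X^{2^i}\bmod g$ and $F=\sum v\,Y^a$. Then $F\equiv f\pmod g$, the degree of $F$ is below $N$, and each coefficient of $F$ is a small expression. For each $P\in\mathcal P$, query the structure for $f$ at the points $(\bar Y_i(x))_i\bmod P$, for $x=1,\dots,N$. Interpolating the answers gives $\sum\bar v\,\bar Y^a$ modulo $P$. Recover $F$ coefficient by coefficient, and divide it by $g$. With $\eta=1/2$, the $\widetilde O(kL)$ queries dominate the running time. ∎

## 11 Lower Bound for Recurrences and Sparse Polynomials.

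Fix the prime $p$.

### 11.1 Embedding multilinear monomials into powers.

**Definition 4 (Embedding).** An *embedding* of dimension $d$, length $T$ and range $D$ over $K=\mathbb F_{p^\mu}$ consists of weights $w_1,\dots,w_T\in K$, maps $x_1,\dots,x_T:K^d\to K$, and a map $\mathrm{ind}:\{0,1\}^d\to\{0,\dots,D-1\}$, such that
$$y^a=\sum_{j=1}^Tw_j\,x_j(y)^{\mathrm{ind}(a)}\qquad\text{for all }y\in K^d,\ a\in\{0,1\}^d.\tag{3}$$
The weights, and all $x_j(y)$ for a given $y$, must be computable in time $T\cdot\mathrm{poly}(d,\mu)$. The index $\mathrm{ind}(a)$ must be computable in time $\mathrm{poly}(d)$.

Lemma 1 with $s=d$ and $E=2$ gives an embedding with $T,\mu\le\mathrm{poly}(d)$ and $\log D=O(d\log d)$. We now remove the factor $\log d$.

**Lemma 9 (Embedding of constant rate).** For every $\zeta>0$ there is $\kappa=\kappa(p,\zeta)$ such that, for all large $d$, there is an embedding with
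$$D\le2^{\kappa d},\qquad T\le2^{\zeta d},\qquad \mu=2^{o(d)}.$$

*Proof.* Let $s$ be a large constant. Let $H$ be the largest integer with $\prod_{i=0}^H2^is\le d$, and note that $H\to\infty$ as $d\to\infty$. Put $s_i=2^is$ for $i<H$, and $s_H=\lceil d/(s_0\cdots s_{H-1})\rceil$. By the choice of $H$,
$$2^is\le s_i\le2^{2i+1}s^2\quad(0\le i\le H),\qquad d\le d_0:=s_0\cdots s_H\le2d .$$
Pad the monomial to $d_0$ variables, giving the new variables value 1 and exponent 0.

**The construction.** Before round $i$ there are $d_i$ variables, with exponents below $E_i$. We start from $E_0=2$. Let $Q_i$ be the least power of $p$ with $Q_i\ge s_i^2E_i$. Round $i$ splits the variables into groups of size $s_i$, applies Lemma 1 to each group, and multiplies out the resulting sums. This replaces each monomial by a weighted sum of $(Q_i-1)^{d_{i+1}}$ monomials, where
$$d_{i+1}=d_i/s_i,\qquad E_{i+1}=Q_i^{s_i}.$$

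The new exponents depend only on the old exponents, and they are the same in all summands. The new points depend only on the old point and on the summand. The weights depend only on the summand. After round $H$ one variable remains, so we have (3) with $D=E_{H+1}$.

We take $\mu=\prod_i\big((Q_i-1)\log_pQ_i\big)$, so that $K$ contains every field required by Lemma 1. Since $Q_i\le\mu+1$, each of the $T$ summands is computed in time $\mathrm{poly}(d,\mu)$.

**The range.** Let $B_i=d_i\log E_i$, so that $B_{i+1}=d_i\log Q_i$. Since $Q_i\le ps_i^2E_i$, we have $B_1\le2d\log(2ps^2)$. For $1\le i\le H$ we have $\log E_i\ge s^i$, and therefore
$$\frac{B_{i+1}}{B_i}=\frac{\log Q_i}{\log E_i}\le1+\frac{\log p+4\log s+4i+2}{s^i}.$$
For large $s$, the product of the right-hand sides over all $i\ge1$ is at most 2. Thus every $B_i$ is at most $\kappa d$, where $\kappa=4\log(2ps^2)$. In particular, $\log D=B_{H+1}\le\kappa d$.

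**The length.** We have
$$\log T\le\sum_id_{i+1}\log Q_i=\sum_i\frac{B_{i+1}}{s_i}\le\frac{2\kappa d}s .$$
This is at most $\zeta d$ once $s$ is large enough.

**The field.** Since $Q_{i+1}\ge Q_i^2$, we have $\mu\le\prod_iQ_i^2\le Q_H^4$. Finally,
$$\log Q_H=B_{H+1}/s_H\le\kappa d/2^H=o(d). \qquad ∎$$

### 11.2 The reduction.

For Boolean vectors $a$ and $b$ we have $(\mathbf 1-b)^a=[\langle a,b\rangle=0]$. Writing $x_{b,j}=x_j(\mathbf 1-b)$, identity (3) becomes
$$[\langle a,b\rangle=0]=\sum_jw_j\,x_{b,j}^{\mathrm{ind}(a)}.\tag{4}$$

**Lemma 10 (The recurrence of a list of vectors).** Take an embedding, a list of $n$ Boolean vectors $b$, and coefficients $\rho_b\in\mathbb F_p$. Put $k=nT\mu$. In time $\widetilde O(k)\cdot\mathrm{poly}(d,\mu)$ one can compute a recurrence of order $k$ over $\mathbb F_p$, with its initial values, such that
$$u_{\mathrm{ind}(a)}=\sum_b\rho_b\,[\langle a,b\rangle=0]\qquad\text{for all }a\in\{0,1\}^d.$$
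Its characteristic polynomial $g$ vanishes at every $x_{b,j}$.

*Proof.* Let $\phi:K\to\mathbb F_p$ be an $\mathbb F_p$-linear map with $\phi(1)=1$. Define
$$u_i=\sum_{b,j}\rho_b\,\phi\big(w_jx_{b,j}^{\,i}\big).$$
The formula for $u_{\mathrm{ind}(a)}$ follows from (4).

Let $g_{b,j}\in\mathbb F_p[X]$ be the characteristic polynomial of multiplication by $x_{b,j}$ on $K$. It is monic of degree $\mu$ and vanishes at $x_{b,j}$, so it annihilates the summand with index $(b,j)$. Hence $g=\prod_{b,j}g_{b,j}$ has degree $k$ and annihilates $u$.

The generating function of each summand is a fraction whose denominator is the reversal of $g_{b,j}$. Its numerator is determined by the first $\mu$ terms. Add these fractions along a balanced binary tree, and multiply the $g_{b,j}$ along the same tree. One power series division then gives $u_0,\dots,u_{k-1}$. ∎

**Proof of Theorem 3.** Let $A,B$ be an instance of OV with $n$ vectors on each side and $d=\lceil C\log n\rceil$. All coefficients $\rho$ below are independent and uniform in $\mathbb F_p$. An empty sum of such coefficients is zero, while a nonempty sum is nonzero with probability at least $1/2$. Repetition makes all error probabilities small at a polylogarithmic cost.

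*Item 1.* Apply Lemma 9 with $\zeta=\delta/(5C)$, and Lemma 10 to $B$. Then
$$n\le k\le n^{1+\delta/5+o(1)},\qquad D\le k^c\ \text{ for }c=\kappa(C+1).$$
Compute $u_{\mathrm{ind}(a)}$ for all $a\in A$, and accept if one of these terms is nonzero. If there is no orthogonal pair, we reject. Otherwise we accept with probability at least $1/2$. The total time is
$$n^{(1+\delta/5)(2-\delta)+o(1)}=O(n^{2-\delta/2}).$$
The exponent does not depend on $C$, so Conjecture 1 fails.

*Items 2 and 3.* Keep the same parameters, and let $f=\sum_{a\in A}\rho_aX^{\mathrm{ind}(a)}$. By (4),
$$\sum_jw_jf(x_{b,j})=\sum_{a\in A}\rho_a\,[\langle a,b\rangle=0].$$
So it suffices to evaluate $f$ at the $nT\le k$ points $x_{b,j}$. For item 3 we do this directly, noting that $\log|K|=n^{o(1)}$. For item 2 we compute $f\bmod g$, with $g$ from Lemma 10. This remainder agrees with $f$ at all the points, and dense multipoint evaluation over $K$ takes time $k\,n^{o(1)}$. In both cases the total time is again $O(n^{2-\delta/2})$.

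*Item 4.* Split $B$ into $O(n/n')$ lists of length $n'=\lceil n^{1/(2\Gamma)}\rceil$, repeating vectors if necessary. Apply Lemma 9 with $\zeta=\delta/(10\Gamma C)$, and Lemma 10 to each list. For large $n$, the order satisfies $n'\le k\le(n')^{1+\delta/4}$, and $D\le k^c$ for $c=2\Gamma\kappa(C+1)$.

Preprocess each recurrence, and query it at $\mathrm{ind}(a)$ for every $a\in A$. Construction and preprocessing take total time $O(n^{13/8})$. The queries take time
$$O\big(n^2k^{1-\delta}/n'\big)=O\big(n^{2-3\delta/(8\Gamma)}\big).$$
Including the repetitions, OV is solved in time $O(n^{2-\delta/(3\Gamma)})$ for every $C$.

*Arbitrary indices.* In any dimension $d$, use the embedding given by a single application of Lemma 1. Then $k=n\cdot\mathrm{poly}(d)$ and $\log D=O(d\log d)$. The reduction of item 1 runs in time $n^{2-\delta}\,\mathrm{poly}(d)$. ∎

Items 1, 2 and 4 extend to every fixed ring $R$ of Section 2. Choose a prime $p$ dividing $M$, lift the instance from $\mathbb F_p$ to $\mathbb Z/M\subseteq R$, and reduce the answers modulo $p$. Under Conjecture 1, the optimal exponents of Many Terms and Sparse Remainder over $R$ are therefore below 2 for every $c$, and tend to 2 as $c\to\infty$.
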